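# A short proof of the Hamilton–Tian conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that at a small scale $r$, every time slice of a Fano Kähler–Ricci flow is $O(r^\alpha)$-close, in distances and volumes, to a smooth metric with almost nonnegative Ricci curvature. That metric is one implicit Euler step of the flow. Blow-up limits of the flow are therefore ordinary noncollapsed Ricci limit spaces. This gives a short proof of the Hamilton–Tian conjecture, including the codimension four estimate, in which classical Cheeger–Colding theory is used without any extension.

## 1. Introduction

Let $(M,J)$ be a Fano manifold of complex dimension $n$, and put $m=2n$. Let $\omega(t)\in2\pi c_1(M)$, $t\ge0$, solve
$$\partial_t\omega=-\operatorname{Ric}\omega+\omega .$$
We identify Kähler forms with their Riemannian metrics. The following theorem is the Hamilton–Tian conjecture [Ti]. It contains Theorem 1.1 of Chen–Wang [CW3].

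**Theorem 1.** *Every sequence $t_i\to\infty$ has a subsequence along which $(M,\omega(t_i))$ converges in the Gromov–Hausdorff topology to a compact length space $\hat M=\mathcal R\sqcup\mathcal S$ with these properties.*

1. *$\mathcal R$ is open and is a smooth Kähler manifold $(\mathcal R,\hat g,\hat J)$. On $\mathcal R$ the metrics and complex structures converge in the smooth Cheeger–Gromov sense.*
2. *$\dim_{\mathcal H}\mathcal S\le 2n-4$, and $\hat M$ is the metric completion of $(\mathcal R,\hat g)$.*
3. *There is a smooth function $\hat f$ on $\mathcal R$ such that $\nabla\hat f$ is holomorphic and $\operatorname{Ric}(\hat g)-\hat g=-L_{\nabla\hat f}\,\hat g$.*

### Previous proofs

The theorem is due to Chen–Wang [CW1] for $n=2$ and to Tian–Z. Zhang [TZ] for $n\le3$. In general it is due to Chen–Wang [CW2, CW3] and Bamler [Ba1]. The main obstacle is that no lower Ricci bound is available along the flow.

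* Chen–Wang extend Cheeger–Colding theory to a class of singular Ricci-flat spaces. They then bound a "canonical radius" using distance distortion estimates and reduced geodesics.
* Bamler builds a structure theory for Ricci flows with bounded scalar curvature [Ba1], and later for all noncollapsed Ricci flows [Ba2].
* F. Wang–X. Zhu [WZ] use the partial $C^0$ estimate of Liu–Székelyhidi and K. Zhang [Zh]. Their Theorem 1.1 gives the codimension four bound when the limit is Kähler–Einstein.
* The most direct full proof I know is that of Tian, Q. Zhang, Z. Zhang, M. Zhu and X. Zhu [TZZZZ]. It starts from Green function estimates and a Kato bound for $|\mathrm{Ric}|^2$ from [TQ]. It proves an integral Laplace comparison for a conformal metric, and then extends the Cheeger–Colding and Cheeger–Colding–Tian theories to that metric. A related structure theory under Kato bounds is developed in [CMT].

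Each of the full proofs thus rebuilds the structure theory of limit spaces in a new setting.

### What is new

The following comparison theorem makes that step unnecessary.

**Theorem 2.** *There is $\alpha=\alpha(n)>0$ such that for every $L\ge1$ there are $C,r_0>0$, depending on $L$ and $\omega(0)$, with the following property. Let $t\ge1$, $0<r\le r_0$ and $\omega=r^{-2}\omega(t)$. Then $M$ carries a Kähler metric $\eta$ with*
$$\operatorname{Ric}\eta\ge-\sqrt r\,\eta,$$
*and for every $x\in M$ there is $y\in M$ such that:*

* *the pointed Gromov–Hausdorff distance between $B_\omega(x,L)$ and $B_\eta(y,L)$ is at most $Cr^\alpha$;*
* *$|\operatorname{Vol}_\omega B_\omega(x,\ell)-\operatorname{Vol}_\eta B_\eta(y,\ell)|\le Cr^\alpha$ for $0<\ell\le L$.*

We prove Theorem 2 in §3 and deduce Theorem 1 in §§4–6. The only estimates along the Fano flow that we quote are Perelman's, from which all the proofs above also start. Beyond them we use no pseudolocality, reduced geometry, or distance distortion estimates. We also use no Sobolev, heat kernel or Green function bounds, no integral curvature bounds, no partial $C^0$ estimate, and no existing codimension four theorem.

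Several ideas come from elsewhere:

* K. Zhang [Zh] used the auxiliary equation $\operatorname{Ric}\eta=\omega(t)$ to transfer Bergman kernel bounds to the flow. Our $\eta$ is instead a very short step of a Ricci iteration, as in Rubinstein [Ru].
* Y. Li controlled distances through Kähler potentials [Li1], and applied Savin's theorem to Kähler metrics [Li2].
* Lemma 5 is Anderson's blow-up argument [An].
* The slicing in Proposition 6 is an elementary version of an argument in [CCT, Ch].
* Section 6 adapts an argument of [TZ].

## 2. Notation and quoted results

Write $dd^c=\sqrt{-1}\,\partial\bar\partial$ and $\Delta=\operatorname{tr}_\omega dd^c$, which is half the Riemannian Laplacian. Define the Ricci potential $u(t)$ by $\omega-\operatorname{Ric}\omega=dd^cu$, normalized so that $d\mu=e^{-u}\omega^n/\int\omega^n$ is a probability measure. With $a(t)=\int u\,d\mu$,
$$\partial_t\omega=dd^cu,\qquad \partial_t\omega^n=(\Delta u)\,\omega^n,\qquad \partial_tu=\Delta u+u-a. \tag{1}$$
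Positive constants $C,c$ may depend on $\omega(0)$ and may change from line to line.

**(A) Perelman's estimates** [ST]. Along the flow, $|u|+|\nabla u|+|\Delta u|\le C$, and $\operatorname{Vol}B(x,r)\ge c\,r^m$ for $r\le1$. In particular $\partial_tu$ and the scalar curvature are bounded.

**(B) The Aubin–Yau theorem** [Au, Ya]. Let $(M,\omega)$ be compact Kähler, $\varepsilon>0$ and $F\in C^\infty(M)$. There is a Kähler metric $\eta=\omega+dd^c\chi$ with $\eta^n=e^{\varepsilon\chi+F}\omega^n$. By the maximum principle, $\varepsilon|\chi|\le\sup|F|$.

**(C) Classical Cheeger–Colding theory.** On a complete $m$-manifold with $\operatorname{Ric}\ge-1$, let $B=B(y,L)$ and let $\gamma_{pq}$ denote a minimal geodesic from $p$ to $q$. The segment inequality [CC0, Theorem 2.11] states that for $f\ge0$,
$$\int_{B\times B}\Big(\int_{\gamma_{pq}}f\Big)\,dp\,dq\le C(m,L)\operatorname{Vol}(B)\int_{B(y,2L)}f .$$
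Let $X$ be a noncollapsed pointed limit of such manifolds. Then [Co], [CC0], [CC1, §§4–6] and [CC2, §3] give the following.

* Volumes of balls converge to their $\mathcal H^m$-measures in $X$.
* Tangent cones of $X$ are metric cones and satisfy the splitting theorem.
* The points at which no tangent cone splits off $\mathbb R^{k+1}$ form a set of Hausdorff dimension at most $k$.
* A tangent cone that splits off $\mathbb R^{m-1}$ is $\mathbb R^m$.
* If $K$ is closed and $\mathcal H^{m-1}(K)=0$, any two points of $X\setminus K$ are joined in $X\setminus K$ by curves of length arbitrarily close to their distance.

**(D) The small perturbation theorem** of Savin [Sa], in the parabolic form of Y. Wang [Wa, Theorem 1.1]. Let $Q_b=\{z\in\mathbb C^n:|z|<b\}\times(-b^2,0]$. Suppose that $\varphi_i$ are smooth on $Q_1$, strictly plurisubharmonic in $z$, and solve
$$\partial_s\varphi=\log\det(\varphi_{j\bar k}).$$
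If $\varphi_i\to|z|^2$ and $\partial_s\varphi_i\to0$ uniformly, then $\varphi_i\to|z|^2$ smoothly on $Q_{1/4}$.

Indeed, the cited theorem applied to $\varphi_i-|z|^2$ gives uniform parabolicity and a $C^{2,1/2}$ bound on $Q_{1/2}$. Schauder estimates give the rest.

We also use textbook facts: Bishop–Gromov comparison, harmonic coordinates, Cheeger–Gromov compactness, Bochner formulas and Hörmander's $L^2$ estimate.

## 3. Proof of Theorem 2

Put $\varepsilon=\sqrt r$ and $\Lambda=3L$. In this section constants may depend on $L$, and $\varepsilon$ is small.

### Step 1. The metric $\eta$

Let $\tau=\varepsilon^3$ and
$$F=\frac1\tau\int_{t-\tau}^tu(t')\,dt'-u(t).$$
By (A), $|F|\le C\varepsilon^3$. Since $\omega(t)/\tau=\varepsilon\omega$, equation (1) gives
$$dd^cF=\frac{\omega(t)-\omega(t-\tau)}\tau-\omega(t)+\operatorname{Ric}\omega\le\varepsilon\omega+\operatorname{Ric}\omega .$$
Let $\eta=\omega+dd^c\chi$ solve $\eta^n=e^{\varepsilon\chi+F}\omega^n$. Then $|\chi|\le C\varepsilon^2$ and
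$$\operatorname{Ric}\eta=\operatorname{Ric}\omega-dd^cF-\varepsilon(\eta-\omega)\ge-\varepsilon\eta .$$

For $s\in[-\varepsilon,0]$ put $\omega_s=r^{-2}\omega(t+r^2s)$ and $u_s=u(t+r^2s)$. Let $\Delta_s$ be the Laplacian of $\omega_s$. Then $\partial_s\omega_s=dd^cu_s$ and $|\partial_su_s|+|\Delta_su_s|\le C\varepsilon^4$. Hence
$$\eta=\omega_s+dd^c\chi_s,\qquad \chi_s=\chi+\int_s^0u_\sigma\,d\sigma,$$
and
$$|\chi_s|\le C\varepsilon,\qquad |\chi_s+su_s|\le C\varepsilon^2,\qquad \Big|\log\frac{\eta^n}{\omega_s^n}\Big|\le C_0\varepsilon^3. \tag{2}$$
All these volume forms agree up to a factor $1+O(\varepsilon^3)$. Unless stated otherwise, volumes and integrals of functions refer to $\eta$.

Suppose that $\beta,\beta'$ are Hermitian metrics with $|\log(\beta'^n/\beta^n)|\le C_0\varepsilon^3$, and set
$$E(\beta,\beta')=\operatorname{tr}_\beta\beta'-n+C_0\varepsilon^3 .$$
The eigenvalues $\lambda_j$ of $\beta'$ relative to $\beta$ satisfy $\sum(\sqrt{\lambda_j}-1)^2\le\sum(\lambda_j-1-\log\lambda_j)\le E$. Thus
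$$E\ge0,\qquad \beta'\le(1+\sqrt E)^2\beta. \tag{3}$$

### Step 2. The metrics are close on average

Fix $y\in M$, and put $V=\operatorname{Vol}B_\eta(y,1)$. By volume comparison, $V\le C$. We claim that
$$\int_{B_\eta(y,2\Lambda)}E(\eta,\omega)\le C\sqrt\varepsilon\,V,\qquad \int_{B_\eta(y,2\Lambda)}\operatorname{tr}_{\omega_s}\eta\le CV. \tag{4}$$

This is a Chern–Levine–Nirenberg type estimate. Let $w=e^{-d_\eta(y,\cdot)}$. Then $d\log w\wedge d^c\log w\le\eta$, and $\int w\le CV$ by Bishop–Gromov. Put $W=w\,e^{-\chi_s/\sqrt\varepsilon}$, and let $T=\eta^j\wedge\omega_s^{n-1-j}$ with $0\le j<n$. Integrating by parts and completing the square,
$$\begin{aligned}
\int W(\omega_s-\eta)\wedge T&=\int W\Big(d\log w-\frac{d\chi_s}{\sqrt\varepsilon}\Big)\wedge d^c\chi_s\wedge T\\
&\le\frac{\sqrt\varepsilon}4\int W\,d\log w\wedge d^c\log w\wedge T\le\frac{\sqrt\varepsilon}4\int W\eta\wedge T .
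\end{aligned}$$
By (2), $W/w=1+O(\sqrt\varepsilon)$. Therefore
$$\int w\,\omega_s\wedge T\le(1+C\sqrt\varepsilon)\int w\,\eta\wedge T .$$
The case $j=n-1$, $s=0$ gives $\int wE(\eta,\omega)\le C\sqrt\varepsilon\,V$. Chaining the cases $j=1,\dots,n-1$ gives $\int w\,\eta\wedge\omega_s^{n-1}\le CV$. Both integrands are nonnegative, and $w\ge e^{-2\Lambda}$ on the ball, so (4) follows.

### Step 3. Smoothing the $\eta$-distance

Let $h=(\Lambda-d_\eta(y,\cdot))_+$. We construct a function $H$ on $M$ with
$$|\nabla H|_\omega\le1+C\sqrt\varepsilon,\qquad \int_M(H-h)^2\le C\varepsilon V. \tag{5}$$

Let $P_sf$ be the value at time $0$ of the solution of $(\partial_\sigma-\Delta_\sigma)f_\sigma=0$ that equals $f$ at time $s$. In Bochner's formula the Ricci term cancels against the evolution of the metric, so $(\partial_\sigma-\Delta_\sigma)|\nabla f_\sigma|^2\le0$. The maximum principle gives
$$|\nabla P_sf|_\omega^2\le P_s\big(|\nabla f|^2_{\omega_s}\big). \tag{6}$$
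This extends to Lipschitz $f$ by approximation. For a family of functions $G_s$, define
$$\mathcal A(G)=\frac1\varepsilon\int_{-\varepsilon}^0P_sG_s\,ds .$$
The operator $\mathcal A$ is positive and $\mathcal A(1)=1$. Set $H=\mathcal A(h)$.

*The gradient bound.* Take $G_s=\chi_s+su_s$. Then
$$(\partial_s-\Delta_s)G_s=n-\operatorname{tr}_{\omega_s}\eta+s(\partial_s-\Delta_s)u_s=-E_s+O(\varepsilon^3),$$
where $E_s=E(\omega_s,\eta)$. By Duhamel's formula and (2),
$$\mathcal A\big((\partial_s-\Delta_s)G\big)=\varepsilon^{-1}\big(G_0-P_{-\varepsilon}G_{-\varepsilon}\big)=O(\varepsilon).$$
Hence $\mathcal A(E)\le C\varepsilon$ at every point of $M$. By (3), $|\nabla h|_{\omega_s}\le1+\sqrt{E_s}$. Now (6) and the Cauchy–Schwarz and Minkowski inequalities give
$$|\nabla H|_\omega\le\mathcal A\big((1+\sqrt E)^2\big)^{1/2}\le1+\mathcal A(E)^{1/2}\le1+C\sqrt\varepsilon .$$

*The $L^2$ bound.* Let $h_\sigma$ be the heat solution equal to $h$ at time $s$, and put $I(\sigma)=\int(h_\sigma-h)^2\omega_\sigma^n$. With norms taken in $\omega_\sigma$,
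$$I'\le-\int\langle\nabla h_\sigma-\nabla h,\nabla h_\sigma\rangle\,\omega_\sigma^n+CI\le\frac14\int|\nabla h|^2\,\omega_\sigma^n+CI .$$
Almost everywhere, $|\nabla h|^2$ is at most $\operatorname{tr}_{\omega_\sigma}\eta$ on $B_\eta(y,\Lambda)$ and vanishes outside. So (4) gives $I'\le CV+CI$. Since $I(s)=0$, we obtain $\int(P_sh-h)^2\le C\varepsilon V$. Averaging over $s$ completes the proof of (5).

### Step 4. The metric $\eta$ is noncollapsed

We have $h\ge2$ on $B_\eta(y,1)$, a set of volume $V$. By (5), $H\ge1$ at some point, and hence $H\ge\frac12$ on an $\omega$-ball of radius $\frac14$. By (A),
$$c\le\int H^2\le2\int h^2+C\varepsilon V\le CV .$$
Thus $V\ge c$ for every $y$. Consequently, for both $\omega$ and $\eta$, every ball of radius $\delta\le1$ has volume at least $c\delta^m$.

### Step 5. Distances agree outside a small set

Define $\delta$ by $\delta^{3m+2}=\varepsilon^{1/4}$. Thus $\delta=r^\alpha$ with $\alpha=1/(24m+16)$. Write $\bar d=\min(d,\Lambda)$. We claim that for each $y$ there are a point $\Phi(y)$ and a set $N_y$ such that
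$$\operatorname{Vol}N_y\le C\delta^{2m+1},\qquad |\bar d_\omega(\Phi(y),z)-\bar d_\eta(y,z)|\le C\delta\quad\text{for all }z\notin N_y. \tag{7}$$

Let $B=B_\eta(y,\Lambda)$. By (3), the $\omega$-length of an $\eta$-geodesic $\gamma$ exceeds its $\eta$-length by at most $\int_\gamma\sqrt{E(\eta,\omega)}$. The segment inequality for $\eta$, together with (4), gives
$$\int_{B\times B}(d_\omega-d_\eta)_+\le C\varepsilon^{1/4}=C\delta^{3m+2}.$$
By Step 4 we can choose $p=\Phi(y)\in B_\eta(y,\delta)$ with
$$\int_B\big(d_\omega(p,\cdot)-d_\eta(p,\cdot)\big)_+\le C\delta^{2m+2}.$$
Put
$$N_y=\{z\in B:d_\omega(p,z)>d_\eta(p,z)+\delta\}\cup\{|H-h|>\delta\}.$$
Chebyshev's inequality and (5) give the volume bound in (7). For $z\notin N_y$, the definition gives $\bar d_\omega(p,z)\le\bar d_\eta(y,z)+2\delta$.

For the reverse inequality, choose $z_0\in B_\eta(y,\delta)\setminus N_y$. Then $H(z_0)\ge\Lambda-2\delta$ and $d_\omega(p,z_0)\le3\delta$. If $z\notin N_y$ and $d_\omega(p,z)\le\Lambda$, the gradient bound in (5) gives
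$$\Lambda-\bar d_\eta(y,z)=h(z)\ge H(z)-\delta\ge\Lambda-d_\omega(p,z)-C\delta .$$
If $d_\omega(p,z)>\Lambda$, the reverse inequality is trivial. This proves (7).

### Step 6. Conclusion

Given $y,y'$, choose $z\in B_\eta(y',\delta)\setminus(N_y\cup N_{y'})$. Applying (7) to both $y$ and $y'$ gives
$$|\bar d_\omega(\Phi(y),\Phi(y'))-\bar d_\eta(y,y')|\le C\delta. \tag{8}$$

Next we show that $\Phi(M)$ is $C\delta$-dense in $(M,\omega)$. Suppose that $d_\omega(x,\Phi(y))\le1$. Let $\{y_j\}$ be a $\delta$-net of $B_\eta(y,2)$ with at most $C\delta^{-m}$ points. The set $N_y\cup\bigcup_jN_{y_j}$ has volume at most $C\delta^{m+1}$, so it misses some $z\in B_\omega(x,\delta)$. By (7), $z\in B_\eta(y,2)$, so $d_\eta(y_j,z)\le\delta$ for some $j$. By (7) again, $d_\omega(\Phi(y_j),x)\le C\delta$.

Thus the continuous function $d_\omega(\cdot,\Phi(M))$ takes no value in $(C\delta,1)$. Since $M$ is connected, it is at most $C\delta$ everywhere.

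Given $x$, choose $y$ with $d_\omega(x,\Phi(y))\le C\delta$. Density and (8) give the Gromov–Hausdorff estimate. By (7), outside $N_y$ the ball $B_\omega(x,\ell)$ lies between the balls $B_\eta(y,\ell\pm C\delta)$. By volume comparison, the volumes of these two balls differ by at most $C\delta$. With (2), this gives the volume estimate. ∎

Let $\theta(x,t,r)$ be the volume of $B_{\omega(t)}(x,r)$ divided by the volume of a Euclidean $r$-ball. The next statement is also proved, with a better exponent, in [TZZZZ].

**Corollary 3.** *There is $r_0>0$ such that $\theta(x,t,r')\ge\theta(x,t,r)-Cr^\alpha$ whenever $t\ge1$ and $0<r'\le r\le r_0$.*

*Proof.* For $r'\in[r/2,r]$, use Theorem 2 with $L=1$ and Bishop–Gromov for $\eta$. For smaller $r'$, iterate. The errors $C(2^{-k}r)^\alpha$ form a geometric series. ∎

## 4. The regular set

For $t\ge1$ define the curvature radius
$$\rho(x,t)=\sup\{r\le1:|\mathrm{Rm}|\le r^{-2}\text{ on }B_{\omega(t)}(x,r)\}.$$
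It is positive and $1$-Lipschitz in $x$. Although it involves only one time slice, it controls all derivatives of curvature.

**Lemma 4.** *For each $k\ge1$, $|\nabla^k\mathrm{Rm}|\le C_k\,\rho^{-2-k}$.*

*Proof.* If not, there are $x_i,t_i,r_i$ with $r_i/\rho(x_i,t_i)\to0$ such that $\omega_i=r_i^{-2}\omega(t_i)$ satisfies $|\nabla^k\mathrm{Rm}|(x_i)=1$. The curvature of $\omega_i$ tends to zero on balls of any fixed radius about $x_i$. By noncollapsing, the injectivity radius at $x_i$ tends to infinity. So in suitable harmonic coordinates $z$, the metrics converge in $C^{1,1/2}_{\rm loc}$ to $(\mathbb C^n,dd^c|z|^2)$. The complex structures converge in the same sense, since they are parallel.

We first make the coordinates holomorphic. For large $i$, the ball $B(x_i,10)$ is Stein, and on it $dd^c\,d(x_i,\cdot)^2+\operatorname{Ric}\omega_i\ge\omega_i$. Hörmander's estimate solves $\bar\partial f^j=\bar\partial z^j$ with $f^j\to0$ in $L^2$. The $f^j$ are harmonic, so they tend to zero in $C^{2,1/2}_{\rm loc}$. Replace $z^j$ by $z^j-f^j$.

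In these holomorphic coordinates, $\omega_i\to dd^c|z|^2$ in $C^{1,1/2}$ on $\{|z|<3\}$. The local $dd^c$-lemma gives $\omega_i=dd^c\varphi_i^0$ on $\{|z|<1\}$, with $\varphi_i^0\to|z|^2$ uniformly.

For $s\in[-1,0]$, the metrics
$$\tilde\omega_i(s)=r_i^{-2}(1-r_i^2s)\,\omega\big(t_i-\log(1-r_i^2s)\big)$$
solve $\partial_s\tilde\omega_i=-\operatorname{Ric}\tilde\omega_i$ with $\tilde\omega_i(0)=\omega_i$. Their scalar curvature is $O(r_i^2)$. Hence, in our fixed chart, $\log\det\tilde\omega_i(s)\to0$ uniformly on $Q_1$. Put
$$\varphi_i(s)=\varphi_i^0+\int_0^s\log\det\tilde\omega_i(\sigma)\,d\sigma .$$
Then $dd^c\varphi_i(s)=\tilde\omega_i(s)$, and the $\varphi_i$ satisfy the hypotheses of (D). So $\omega_i\to dd^c|z|^2$ smoothly near the origin. This contradicts $|\nabla^k\mathrm{Rm}|(x_i)=1$. ∎

### Limits and blow-ups

Let $t_i\ge1$, $r_i\le1$ and $\omega_i=r_i^{-2}\omega(t_i)$. Suppose that $(M,\omega_i,x_i)\to(X,x)$ in the pointed Gromov–Hausdorff topology. Along a subsequence, the $1$-Lipschitz functions $\rho_i=\rho(\cdot,t_i)/r_i$ converge to a function $\rho_X:X\to[0,\infty]$. Define
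$$\mathcal R(X)=\{\rho_X>0\},\qquad\mathcal S(X)=\{\rho_X=0\}.$$
By Lemma 4, noncollapsing and Cheeger–Gromov compactness, the open set $\mathcal R(X)$ is a smooth Kähler manifold. Along a further subsequence, the metrics and complex structures converge smoothly on its compact subsets.

First take $r_i=1$. The total volume is constant, so (A) and Gromov's compactness theorem give a compact limit $\hat M$. Put $\mathcal R=\mathcal R(\hat M)$ and $\mathcal S=\mathcal S(\hat M)$. **This gives part 1 of Theorem 1.**

If instead $r_i\to0$, we call $(X,x,\rho_X)$ a *blow-up*. Blow-ups have three basic properties.

**(B1)** Every sequence with $r_i\to0$ subconverges to a blow-up. Every blow-up is a noncollapsed limit of smooth manifolds with $\operatorname{Ric}\ge-o(1)$, so (C) applies to it. If $X=\mathbb R^m$, then $\theta(x_i,t_i,r_i)\to1$.

To see this, apply Theorem 2 with $L=L_i\to\infty$ slowly, and use (A), Gromov compactness and volume convergence.

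**(B2)** Let $X$ be $\hat M$ or a blow-up, and let $p_j\in X$ and $\lambda_j\to0$. Then $(X,\lambda_j^{-1}d,p_j,\lambda_j^{-1}\rho_X)$ subconverges to a blow-up. In particular, limits of singular points are singular.

This follows from (B1) by taking a diagonal sequence.

**(B3)** The regular part of a blow-up is Ricci-flat.

Indeed, by (A),
$$\operatorname{Ric}\omega_i=r_i^2\omega_i-dd^cu(t_i),\qquad|\nabla u(t_i)|_{\omega_i}\le Cr_i, \tag{9}$$
so $\operatorname{Ric}\omega_i\to0$ as distributions on $\mathcal R(X)$.

**Lemma 5.** *If a blow-up $X$ has $\mathbb R^m$ as a tangent cone at $p$, then $p\in\mathcal R(X)$.*

*Proof.* Otherwise (B2) gives a blow-up sequence $(M,\omega_i,x_i)\to\mathbb R^m$ with $\rho_i(x_i)\to0$. Let $y_i$ minimize $\rho_i(y)/(1-d(x_i,y))$ over the open ball $B(x_i,1)$. Put $\lambda_i=\rho_i(y_i)$ and $D_i=1-d(x_i,y_i)$. Then $\lambda_i/D_i\to0$, and $\rho_i\ge\lambda_i/2$ on $B(y_i,D_i/2)$. Hence $(M,\lambda_i^{-2}\omega_i,y_i)$ subconverges smoothly to a complete Ricci-flat manifold $(Y,y)$.

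We also have $(M,\omega_i,y_i)\to\mathbb R^m$, so $\theta(y_i,t_i,r_i)\to1$ by (B1). By Corollary 3, every ball about $y$ in $Y$ has at least Euclidean volume. By Bishop–Gromov rigidity, $Y$ is flat. Smooth convergence then gives $\rho_i(y_i)\ge2\lambda_i$ for large $i$, a contradiction. ∎

## 5. Codimension four

**Proposition 6.** *Every blow-up $X$ satisfies $\dim_{\mathcal H}\mathcal S(X)\le m-4$. For $n=1$ this means $\mathcal S(X)=\emptyset$.*

*Proof.* By (C) and Lemma 5, it suffices to prove the following for $1\le k\le\min(3,m)$:

> If a tangent cone $Y$ of a blow-up splits off $\mathbb R^{m-k}$, then $Y=\mathbb R^m$.

The case $k=1$ is part of (C). Let $k\in\{2,3\}$, assume the case $k-1$, and write $Y=\mathbb R^{m-k}\times C(Z)$. We may assume that $Z$ is connected, since otherwise $C(Z)$ contains a line and $Y$ splits further.

By (B2), $Y$ is itself a blow-up. Away from the axis $\mathbb R^{m-k}\times\{\text{vertex}\}$, its tangent cones also split off the radial direction. By induction and Lemma 5, all points off the axis are regular. With (B3), this shows that $Z$ is a closed smooth $(k-1)$-manifold whose cone is Ricci-flat.

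*The case $k=3$.* The surface $Z$ has curvature $1$. It is orientable because $\mathcal R(Y)$ is Kähler. So $Z$ is the unit sphere and $Y=\mathbb R^m$.

*The case $k=2$.* Here $Z$ is a circle, of length $\beta\le2\pi$ by volume comparison. Suppose that $\beta<2\pi$. Let
$$\Pi=(\xi,R):Y\to\mathbb R^{m-2}\times[0,\infty)$$
consist of the projection to the axis and the distance from the axis. Parallel transport around the circle $\gamma_b=\Pi^{-1}(b,1)$ fixes $\mathbb R^{m-2}$ and rotates the orthogonal plane by $\pm\beta$. It commutes with $J$, so both subspaces are complex. Its complex determinant is therefore $e^{\pm\sqrt{-1}\beta}\ne1$.

Let $(M,\omega_i,x_i)$ be a blow-up sequence converging to $Y$, based at $\Pi^{-1}(0,0)$. Use the smooth convergence to regard $U=\{|\xi|<2,\ \frac12<R<2\}$ as a subset of $M$. There are smooth, uniformly Lipschitz maps $\Pi_i=(\xi_i,R_i)$ on $B(x_i,5)$ that converge uniformly to $\Pi$ and equal $\Pi$ on $U$.

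To construct them, let $\pi_i$ be Gromov–Hausdorff approximations into $Y$. Replace each component $f$ of $\Pi$ by the $1$-Lipschitz function $\inf_q\{f(\pi_iq)+d(\cdot,q)\}$ and smooth it. Then patch the result with $f$ using a fixed cutoff supported near $\overline U$.

By Sard's theorem, the coarea formula and the bound $\operatorname{Vol}B(x_i,5)\le C$ from Theorem 2, the map $\xi_i$ has a regular value $b_i$ with $|b_i|<1$ and $\operatorname{Area}\xi_i^{-1}(b_i)\le C$. Set
$$\Sigma_i=\{\xi_i=b_i,\ R_i\le1\}.$$
For large $i$, uniform convergence gives $\Sigma_i\subset B(x_i,2)$ and $\Pi_i^{-1}(b_i,1)\subset U$. So $\Sigma_i$ is a compact oriented surface whose boundary is exactly $\gamma_{b_i}$. By (9) and Stokes' theorem,
$$\int_{\Sigma_i}\operatorname{Ric}\omega_i=r_i^2\int_{\Sigma_i}\omega_i-\int_{\gamma_{b_i}}d^cu(t_i)\longrightarrow0 .$$
The Ricci form is the curvature of $\det T^{1,0}M$. Hence the determinant of the $\omega_i$-holonomy around $\gamma_{b_i}$ is $\exp\big(\pm\sqrt{-1}\int_{\Sigma_i}\operatorname{Ric}\omega_i\big)$, which tends to $1$. This contradicts the smooth convergence on $U$. So $\beta=2\pi$. ∎

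### Proof of part 2 of Theorem 1

**The dimension bound.** If $n=1$, then $\mathcal S=\emptyset$ by (B2) and Proposition 6. Let $n\ge2$ and fix $\nu>m-4$. We claim that for all sufficiently small $r$ and all $x\in\hat M$, the set $\mathcal S\cap\overline B(x,r)$ can be covered by finitely many balls whose radii satisfy $\sum r_j^\nu\le\frac12r^\nu$.

Otherwise, rescale a sequence of counterexamples with $r\to0$ to unit size, and pass to a blow-up $(X,x)$. The compact set $\mathcal S(X)\cap\overline B(x,1)$ has $\mathcal H^\nu$-measure zero. So it has a finite cover by open balls with $\sum r_j^\nu\le\frac12$. Limits of singular points are singular, so the corresponding balls cover the counterexamples far out in the sequence. This is a contradiction.

Iterating the claim $k$ times gives a cover with $\sum r_j^\nu\le2^{-k}r^\nu$. Thus $\mathcal H^\nu(\mathcal S)=0$, and $\dim_{\mathcal H}\mathcal S\le m-4$.

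**The metric completion.** In any blow-up, Proposition 6 and (C) show that the regular set is dense, and that regular points are joined within it by almost minimizing curves. Fix $\zeta\in(0,\frac12)$. There is then $c>0$ such that the following hold for all sufficiently small $r$.

* Every ball of radius $\zeta r$ in $\hat M$ contains a point with $\rho_{\hat M}\ge cr$.
* Any two points $p,q$ with $\rho_{\hat M}\ge cr$ and $d(p,q)\le2r$ are joined in $\mathcal R$ by a curve of length at most $d(p,q)+\zeta r$.

Both follow by contradiction from (B2). A failure of the first would give a blow-up containing a ball of singular points. For the second, take an almost minimizing regular curve in the blow-up and approximate it by broken geodesics in $\hat M$. These stay in $\mathcal R$ because $\rho_{\hat M}$ is $1$-Lipschitz.

The first statement shows that $\mathcal R$ is dense. Given $p,q\in\mathcal R$, divide a minimal geodesic between them into pieces of equal small length $r$. Move the interior division points using the first statement, and join consecutive points using the second. The result is a curve in $\mathcal R$ of length at most $(1+3\zeta)d(p,q)$. So $\hat M$ is the completion of $(\mathcal R,\hat g)$. ∎

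## 6. The soliton equation

Let $\mathcal L=\bar\partial^*\bar\partial$ act on complex functions, with the adjoint taken in $L^2(\mu)$. Since $\operatorname{Ric}\omega+dd^cu=\omega$, the weighted Bochner formula [Fu] reads
$$\|\bar\nabla\bar\nabla\psi\|^2=\|\mathcal L\psi\|^2-\langle\mathcal L\psi,\psi\rangle, \tag{10}$$
with norms in $L^2(\mu)$. So the nonzero eigenvalues $\lambda_j$ of $\mathcal L$ are at least $1$.

Expand $u-a=\sum c_je_j$ in the corresponding orthonormal eigenfunctions. By (1), $\partial_t\,d\mu=-(u-a)\,d\mu$, and therefore
$$a'=\int\big(|\bar\partial u|^2-(u-a)^2\big)\,d\mu=\sum(\lambda_j-1)|c_j|^2\ge0. \tag{11}$$
Since $a$ is bounded, $a'$ is integrable on $[0,\infty)$.

Moreover $a''\le C$. To see this, differentiate the integral in (11). Bochner's formula and (1) give $(\partial_t-\Delta)|\bar\partial u|^2\le|\bar\partial u|^2$, and
$$\int\Delta|\bar\partial u|^2\,d\mu=\int|\bar\partial u|^2\big(|\bar\partial u|^2-\Delta u\big)\,d\mu .$$
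This integral and all the remaining terms are bounded by (A). A nonnegative integrable function whose derivative is bounded above tends to zero. Hence $a'(t)\to0$.

Put $\psi=\sum\lambda_j^{-1}c_je_j$. By (10) and (11),
$$\|\psi-(u-a)\|^2=\sum(1-\lambda_j^{-1})^2|c_j|^2\le a',\qquad\|\bar\nabla\bar\nabla\psi\|^2=\sum(1-\lambda_j^{-1})|c_j|^2\le a'. \tag{12}$$

The functions $u(t_i)$ are bounded and satisfy $\Delta u=n-\operatorname{tr}_\omega\operatorname{Ric}\omega$. By elliptic estimates, a subsequence converges smoothly on compact subsets of $\mathcal R$ to a function $\hat u$, and
$$\operatorname{Ric}\hat\omega+dd^c\hat u=\hat\omega .$$
Pair $\bar\nabla\bar\nabla u(t_i)$ with a compactly supported tensor on $\mathcal R$ and integrate by parts. By (12) and $a'(t_i)\to0$, the pairing tends to zero. Thus $\bar\nabla\bar\nabla\hat u=0$.

It follows that $\nabla\hat u$ is holomorphic and $\nabla^2\hat u$ is $\hat J$-invariant, so $\operatorname{Ric}(\hat g)+\nabla^2\hat u=\hat g$. With $\hat f=\hat u/2$ this is
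$$\operatorname{Ric}(\hat g)-\hat g=-L_{\nabla\hat f}\,\hat g .$$
This proves part 3 and completes the proof of Theorem 1. ∎
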